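# Positive transversality for smooth unimodal maps of every critical order

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every real $\ell>1$ we prove positive transversality for the family $|x|^\ell+c$ at all parameters where the critical orbit is periodic, or bounded and summable. There is no restriction on the combinatorics. The same holds for all sufficiently small $C^3$ perturbations of the family within the class of maps of critical order $\ell$. Monotonicity of entropy therefore persists under such perturbations. We also treat an explicit class of concave families $\lambda g$. The proof uses only real variables.

## 1. Introduction

Let $f_c$ be a family of unimodal maps with turning point $x_*$ independent of $c$, and put $c_n=f_c^n(x_*)$. A parameter is *periodic* if $x_*$ has least period $q<\infty$. It is *summable* if $(c_n)$ is bounded and $\sum_n|Df_c^n(c_1)|^{-1}<\infty$; we then put $q=\infty$. Collet–Eckmann parameters are summable, as are those at which $x_*$ lands on a repelling cycle. *Positive transversality* is the inequality

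$$Q:=\sum_{0\le n<q}\frac{(\partial_cf_c)(c_n)}{Df_c^n(c_1)}>0 .$$

At a periodic parameter, $Q=\frac{d}{dc}f_c^q(x_*)\big/Df_c^{q-1}(c_1)$.

### Previous results

Monotonicity of entropy for $x^2+c$ is due to Sullivan, Milnor–Thurston and Douady–Hubbard [MT, D]; see [AG] for a real-variable treatment. Tsujii [Ts] derived it from $Q>0$ at periodic parameters. For the polynomials $z^d+c$, Levin [L] and Avila [A] proved $Q\ne0$ at summable parameters.

Levin, Shen and van Strien [LSS1, LSS2] proved positive transversality for families with suitable holomorphic extensions. They also treated power laws with real exponents $\ell_-,\ell_+$ on the two sides of $0$. For these, [LSS1, Theorem 1.2] gives $Q>0$ at a periodic parameter if the critical orbit has at most $L$ negative points and $\ell_\pm\ge\ell_0(L)$. Odd integer exponents are treated there under other combinatorial restrictions.

A 2026 preprint of Benedicks and Rodrigues [BR] states monotonicity of kneading sequences and entropy for the exact power law, for all $\ell>1$. It argues by Teichmüller contraction at periodic parameters for $\ell=2^j/k$ with $k$ odd, and reaches other exponents by continuity. We do not use that work, and we claim no priority for its monotonicity statement.

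### New results

Fix a real number $\ell>1$. Let $S$ denote the Schwarzian derivative.

**Theorem A.** *There is $\varepsilon=\varepsilon(\ell)>0$ with the following property. Let $(c,x)\mapsto\eta_c(x)$ be $C^3$ on $\mathbb R^2$, and suppose that for all $c$*

$$\eta_c(0)=0,\qquad \|\eta_c-\mathrm{id}\|_{C^3(\mathbb R)}+\|\partial_c\eta_c\|_{C^1(\mathbb R)}\le\varepsilon .$$

*Then $f_c=|\eta_c|^\ell+c$ satisfies $Q>0$ at every periodic or summable parameter. Its kneading sequence is monotone in $c$, its entropy is nonincreasing, and distinct periodic parameters have distinct kneading sequences.*

*In particular, for $f_c(x)=|x|^\ell+c$, every periodic or summable parameter satisfies*

$$\sum_{0\le n<q}\frac1{Df_c^n(c)}>0 .$$

For equal exponents, this removes both restrictions in [LSS1, Theorem 1.2]. It goes beyond [BR] in three ways.

1. The strict inequality is proved for every real exponent. A limit in $\ell$ would by itself give only $Q\ge0$.
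2. It covers preperiodic and infinite critical orbits. This extends the Levin–Avila theorem, for real maps, to all real exponents.
3. It covers an open set of smooth families, which need not be analytic or even. To my knowledge this is new even for $\ell=2$.

The next theorem is not perturbative. It concerns the question, recalled in [LSS1, §3.3], of which families $\lambda g$ are monotone. The answers given there require a holomorphic extension of $g$; a different criterion is announced in [Ta].

**Theorem B.** *Let $\eta:[0,1]\to[-1,1]$ be an increasing $C^3$ diffeomorphism with $S\eta\le0$, and suppose that $g=1-|\eta|^\ell$ is concave. Then the family $\lambda g$, $0<\lambda\le1$, satisfies $Q>0$ at every periodic or summable parameter. Its entropy is nondecreasing in $\lambda$.*

We do not treat unequal exponents $\ell_-\ne\ell_+$ or flat critical points.

Both theorems follow from a positivity theorem for a single map. Put

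$$\alpha=1/\ell,\qquad \theta=1-\alpha^2 .$$

Let $I=[A_0,W_0]$ with $A_0\le0<W_0$. Let $T=|F|^\ell$, where $F\in C^3(I)$, $F'>0$ and $T(A_0)=T(W_0)=W_0$. Thus $T:I\to I$ is unimodal with critical *value* $0$. Set

$$\Gamma=\frac{TT''}{(T')^2}=1-\alpha+\alpha\frac{FF''}{(F')^2}.$$

Call $T$ *admissible* if it is of one of two types.

- **Type I:** $SF\le0$ and $T$ is convex.
- **Type II:** $ST\le0$ and $S(F\circ T)\le0$ away from the critical point, and $\theta/2\le\Gamma\le\theta$.

**Theorem C.** *Let $T$ be admissible and put $X_n=T^n(0)$. Suppose that $0$ has least period $q$, or that $q=\infty$ and $\sum_n|DT^n(0)|^{-1}<\infty$. Then*

$$\rho(X):=\sum_{\substack{0\le n<q\\ X_n\le X}}\frac1{DT^n(0)}$$

*is nonnegative on $[0,W_0]$, and $\rho(W_0)>0$.*

For tent maps, the same sum is the classical formula for the invariant density [ITN].

**Method.** Let $R$ be the first return map to $[0,\Xi]$. The values of the Newton map $X-R(X)/R'(X)$ at the points $X_n\le\Xi$, weighted by $1/DT^n(0)$, sum to zero. If the branches of $R$ are convex, the Newton map is increasing. Summation by parts then expresses $\rho(\Xi)$ as a positive combination of earlier values of $\rho$. Section 3 bounds the possible failure of convexity, and Section 4 modifies the Newton map to compensate for it. Nice intervals and Koebe-type estimates are standard tools [MS]; we prove the versions we need.

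## 2. Three inequalities

For a $C^3$ function $\phi$ with $\phi'\neq0$, put

$$\gamma_\phi(y)=1-\alpha-\alpha y\,\frac{\phi''(y)}{\phi'(y)} .$$

Suppose that $G(\phi(y))=|y|^\ell$, and write $X=\phi(y)$ and $Y=|y|^\ell$. For $y\ne0$, differentiation gives

$$\frac{Y}{G'(X)}=\alpha y\phi'(y),\qquad \frac{YG''(X)}{G'(X)^2}=\gamma_\phi(y). \tag{1}$$

So $G$ is convex exactly when $\gamma_\phi\ge0$. Where $\phi>0$, put $\psi=\phi^\alpha$. The chain rule gives

$$\gamma_{\chi\circ\psi}(y)=\gamma_\phi(y)+\frac{y\psi'(y)}{\psi(y)}\,\gamma_\chi(\psi(y)). \tag{2}$$

For $0\le\nu<1$ and $W>0$, define

$$\delta(\nu)=\frac{\theta\nu}{1-\nu},\qquad B_{\nu,W}(Y)=\frac\theta2\Big(1-\frac{1+\nu}{1-\nu}\cdot\frac YW\Big).$$

Note that $B_{\nu,W}(W)=-\delta(\nu)$.

**Lemma 1.** *Suppose that $S\phi\ge0$ on an interval containing $0$ and the points named below. Write $\gamma=\gamma_\phi$, and let $y_0\ne0$.*

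*(a) If $\gamma(y_0)\ge-\delta(\nu)$, then $\gamma(y)\ge B_{\nu,|y_0|^\ell}(|y|^\ell)$ for all $y$ between $0$ and $y_0$.*

*(b) If $\gamma(-y)\ge-d$ with $d\ge0$, then $\gamma(y)\le\theta+\alpha^2d$.*

*(c) If $yy_0\le0$, then*

$$2\alpha|y_0\phi'(y_0)|\le|\phi(y)-\phi(y_0)|\Big(1-\gamma(y_0)+\alpha\frac{|y_0|-|y|}{|y_0|+|y|}\Big).$$

*Proof.* (a) The function $M=\phi''/\phi'$ satisfies $M'\ge M^2/2$ and $\alpha yM=1-\alpha-\gamma$. Hence

$$\alpha y\gamma'=-\alpha^2(yM+y^2M')\le\gamma-\frac\theta2-\frac{\gamma^2}2\le\gamma-\frac\theta2 .$$

So $(\theta/2-\gamma)/|y|^\ell$ is nondecreasing in $|y|$ on each side of $0$. This gives (a).

(b) The function $u=|\phi'|^{-1/2}$ is concave, since $u''=-\frac12uS\phi$. Therefore

$$1-\gamma(y)=\alpha\,\frac{u(y)-2yu'(y)}{u(y)}\ge\alpha\,\frac{u(-y)}{u(y)} .$$

Multiplying by the same inequality at $-y$ gives $1-\gamma(y)\ge\alpha^2/(1+d)\ge\alpha^2(1-d)$.

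(c) Put $L=|y_0|+|y|$ and $k=(1-\alpha-\gamma(y_0))/(2\alpha|y_0|)$. At distance $v$ from $y_0$ in the direction of $y$, concavity gives $0<u\le u(y_0)(1+kv)$. Integrating $u^{-2}$ over $0\le v\le L$ yields

$$|\phi'(y_0)|\le|\phi(y)-\phi(y_0)|\,(1/L+k).$$

Multiply by $2\alpha|y_0|$. ∎

## 3. First return maps are almost convex

In Sections 3–5, $T$ satisfies the hypotheses of Theorem C.

### Windows and branches

A *window* is an interval $(A,W)\subset I$ with $A<0<W$ such that $T^n(A)\ge W$ and $T^n(W)\ge W$ for all $n\ge1$. Write $w=W^\alpha$.

Suppose that a point $X$ of the window first returns to it at time $n$. Then $T^iX>W$ for $0<i<n$, so the set of points with this return time is open. Let $K$ be the closure of one of its components.

The window property forces $T^n=W$ at both ends of $K$. The map $F\circ T^{n-1}$ has no critical point in $K$, so it maps $K$ diffeomorphically onto $[-w,w]$. We call $G=T^n|_K$ a *branch of time $n$*. Its two *parametrizations* are the inverses $\phi:[-w,w]\to K$ of $\pm F\circ T^{n-1}$. They satisfy $G(\phi(y))=|y|^\ell$.

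There are finitely many branches of each time, since each contains a point of $T^{-n}(0)$. A branch with right endpoint $W$ is a *boundary branch*. A window has at most one.

Call a branch *exceptional* if $n=1$ and $T$ is of Type II. Then $\theta/2\le\gamma_\phi\le\theta$. In all other cases, the composition rule for $S$ shows that local inverses of $\pm F\circ T^{n-1}$ have nonnegative Schwarzian derivative. By Lemma 1(a), or directly in the exceptional case,

$$\gamma_\phi(y)\ge B_{0,W}(|y|^\ell)\quad\text{for every convex branch.} \tag{3}$$

**Lemma 2.** *Let $G$ be a convex, non-exceptional boundary branch with $G'(W)=1/\nu$ and increasing parametrization $\phi$. Then*

$$\phi(-y)\le W-\nu(W+y^\ell)\qquad(0\le y\le w). \tag{4}$$

*If $\nu<1$, then also*

$$\gamma_\phi(y)\ge\frac{\theta\,(\phi(y)-|y|^\ell)}{2(1-\nu)W}\qquad(|y|\le w). \tag{5}$$

*Proof.* Lemma 1(c) at $y_0=w$, together with (1), gives

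$$2\nu W\le(W-\phi(-y))\,\frac{2w}{w+y}.$$

Since $y/w\ge y^\ell/W$, this proves (4).

With $X=\phi(y)$ and $Y=|y|^\ell$, convexity gives $X\le W-\nu(W-Y)$. Equivalently, $X-Y\le(1-\nu)(W-Y)$. Now (5) follows from (3). ∎

**Lemma 3.** *Let $G=T^m$ be a convex boundary branch of $(A,W)$, with increasing parametrization $\phi$ and critical point $Z=\phi(0)$. Suppose that the orbit of $0$ meets $(0,W)$.*

*(a) We have $Z>0$. Consequently $G'(W)>1$, there is a unique fixed point $W_1\in(0,Z)$ of $G$, and $G(X)<X$ on $(W_1,W)$.*

*(b) The number $\mu=1/|G'(W_1)|$ is at most $1$.*

*(c) Put $w_1=W_1^\alpha$. If $\mu<1$, then*

$$\gamma_\phi(-w_1)\ge\theta\mu-(1-\alpha^2\mu)\,\delta(\mu^2).$$

*Proof.* (a) Suppose that $Z\le0$. Then $G$ is increasing on $[0,W]$, and the visits of the orbit of $0$ to the window are the points $G^j(0)$. These are not all zero, so they increase strictly to a fixed point. Hence $0$ is not periodic. By convexity $G'\le1$ at these points, which contradicts summability. So $Z>0$. The other assertions follow from convexity, $G(Z)=0$ and $G(W)=W$.

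(b) This is Singer's argument [S]. Suppose that $\mu>1$, so that $W_1$ is attracting with nonzero multiplier. Its cycle cannot attract the critical point, because the orbit of $0$ is periodic or summable. Nor does it attract $\partial I$.

So $T^{2m}$ is an increasing diffeomorphism on the component of the basin containing $W_1$. It fixes both ends of this component and has derivative at least $1$ there. Since $ST\le0$, the function $(DT^{2m})^{-1/2}$ is convex. Hence $DT^{2m}(W_1)\ge1$, a contradiction.

(c) Put

$$e=\frac{\gamma_\phi(-w_1)}\theta,\qquad z=\frac{W-W_1}{W+W_1},\qquad k(x)=\frac{x^2}{1+x}\cdot\frac{1-\alpha^2x}{1-x}.$$

The function $k$ is increasing on $[0,1)$. We must prove $\mu-e\le k(\mu)$. By (3), $e\ge z/(1+z)$.

If $e\ge\mu/(1+\mu)$, then $\mu-e\le\mu^2/(1+\mu)\le k(\mu)$. This covers the case $z\ge\mu$. It also covers exceptional branches, for which $e\ge1/2$.

In the remaining case, apply Lemma 1(c) with $y_0=-w_1$ and $y=w$. Concavity of $\tanh$ on $[0,\infty)$ gives

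$$\frac{w-w_1}{w+w_1}=\tanh(\alpha\operatorname{artanh}z)\ge\alpha z.$$

Since $(W-W_1)/(2W_1)=z/(1-z)$, we obtain

$$\mu\le\frac z{1-z}\Big(1-\frac{\theta z}{1+z}-\alpha^2z\Big)=\frac{z(1-\alpha^2z^2)}{1-z^2}=\frac z{1+z}+k(z).$$

Thus $\mu-e\le k(z)\le k(\mu)$. ∎

Keep this notation, and put $\nu_1=\mu^2$ and $\psi=\phi^\alpha$. The map $\psi:[-w_1,w]\to[w_1,w]$ is increasing, with

$$\psi(-w_1)=w_1,\qquad\psi'(-w_1)=\mu,\qquad\psi(w)=w,\qquad\psi'(w)=1/G'(W)<1 .$$

**Lemma 4.** *The interval $(A,W_1)$ is a window. It has a convex boundary branch $G^2|_{[A_1,W_1]}$ with slope $1/\nu_1$ at $W_1$, and $A_1\le(1-2\nu_1)W_1$.*

*Proof.* The point $W_1$ is the least point of its cycle, so $(A,W_1)$ is a window. The map $\phi_1(y)=\phi(-\psi(y))$, $|y|\le w_1$, parametrizes a boundary branch equal to $G^2$. By (2),

$$\gamma_{\phi_1}(w_1)\ge0,\qquad\gamma_{\phi_1}(-w_1)=(1-\mu)\gamma_\phi(-w_1)\ge0 .$$

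Lemma 1(a) shows that this branch is convex. The bound on $A_1$ is (4) for this branch. ∎

### An invariant estimate

Fix an integer $N\ge1$. For $0\le\nu\le1/2$, call a window $(A,W)$ *$\nu$-good* if the following hold.

- **(G1)** Every parametrization $\chi$ of a branch of time at most $N$ satisfies $\gamma_\chi(y)\ge B_{\nu,W}(|y|^\ell)$.
- **(G2)** If $\nu>0$, there is a convex boundary branch with slope $1/\nu$ at $W$ and with time in $[2,2N]$.

We use the notation of Lemmas 3 and 4 in the following situation.

> **(∗)** The window $(A,W)$ is $\nu$-good, it has a convex boundary branch $G=T^m$ with $m\le2N$, and the orbit of $0$ meets $(0,W)$.

In this situation $W_1\le\frac{1-\nu}{1+\nu}W$. This is trivial for $\nu=0$, and otherwise follows from (4) at $y=w_1$. Hence

$$B_{\nu,W}\ge B_{0,W_1}\quad\text{on }[0,\infty). \tag{6}$$

Consider $X\in(A,W)$ and $1\le n\le N$ such that

$$Y=T^nX<W,\qquad T^iX>W_1\quad(0<i<n).$$

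Let $r$ be the number of intermediate points that lie in $(W_1,W)$. They all lie in the domain of $G$. All but the last lie on its increasing side, since their images under $G$ exceed $W_1$. Therefore

$$X=\chi_r(y),\qquad\chi_r=\chi\circ\psi^{\circ r},\qquad|y|^\ell=Y, \tag{7}$$

where $\chi$ parametrizes a branch of time at most $N$. If $r\ge1$, then $y>-w_1$, and the last intermediate point in $(W_1,W)$ is $\phi(y)$.

**Lemma 5.** *Assume (∗) and (7).*

*(a) If $r=0$ or $y\ge0$, then $\gamma_{\chi_r}(y)\ge B_{\nu,W}(Y)$.*

*(b) If $r\ge1$, $y<0$ and $\mu<1$, then $\gamma_{\chi_r}(y)\ge B_{\nu_1,W_1}(Y)$.*

*Proof.* Write $\gamma_j=\gamma_{\chi_j}$. Every $\chi_j$ is defined on $[-w_1,w]$. For $j\ge1$ it is a local inverse of $\pm F\circ T^i$ for some $i\ge1$, so $S\chi_j\ge0$.

(a) The case $r=0$ is (G1). By (2),

$$\gamma_{j+1}(w)=\gamma_\phi(w)+\psi'(w)\gamma_j(w).$$

Induction gives $\gamma_j(w)\ge-\delta(\nu)$ for all $j$. Now apply Lemma 1(a).

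(b) Put $d=\delta(\nu_1)$. We show by induction that $\gamma_j(-w_1)\ge-d$. For $j=0$, (G1) and (6) give $\gamma_0(-w_1)\ge0$.

Suppose that the bound holds for $j$. Then $\gamma_j(w_1)\le\theta+\alpha^2d$. This follows from Lemma 1(b), or from $\Gamma\le\theta$ if $j=0$ and the branch is exceptional. By (2) and Lemma 3(c),

$$\gamma_{j+1}(-w_1)=\gamma_\phi(-w_1)-\mu\gamma_j(w_1)\ge\theta\mu-(1-\alpha^2\mu)d-\mu(\theta+\alpha^2d)=-d .$$

Lemma 1(a) finishes the proof. ∎

**Corollary 6.** *Under (∗), there is a window with right endpoint $W_1$ that is $\tilde\nu$-good for some $\tilde\nu\in[0,1/2]$.*

*Proof.* If $\nu_1>1/2$, then $A_1<0$. So $(A_1,W_1)$ is a window whose only branch is the convex branch $G^2$. It is $0$-good by (3).

If $\nu_1\le1/2$ and $m\le N$, then $(A,W_1)$ is $\nu_1$-good. Indeed, (G2) is Lemma 4, and (G1) follows from Lemma 5, (6) and $B_{0,W_1}\ge B_{\nu_1,W_1}$.

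If $m>N$, then only $r=0$ occurs in (7). So $(A,W_1)$ is $0$-good by (6). ∎

## 4. Test functions

Fix $\Xi\in(0,W_0)$ such that the orbit of $0$ meets $(0,\Xi]$. For $X\in[0,W_0]$, let $n(X)$ be the least $n\ge1$ with $T^nX\le\Xi$, or $\infty$ if there is none.

A *return* is a pair $X\mapsto Y=T^nX$ with $X\in[0,\Xi]$ and $n=n(X)\le N$. For a return, write

$$\gamma=\frac{Y\,D^2T^n(X)}{DT^n(X)^2},$$

with the limiting value $1-\alpha$ when $Y=0$.

An *allowance* is a continuous nondecreasing function $p:[0,\Xi]\to[0,\theta]$ such that every return satisfies:

- **(P1)** $\gamma\ge-p(Y)$;
- **(P2)** if $p(X)>0$, then $\gamma\ge\max\{0,\,p(X)-p(Y)\}$.

**Lemma 7.** *If (∗) holds and $W_1\le\Xi<W$, then an allowance exists.*

*Proof.* Points of $[W_1,\Xi]$ return by $G$. Nonnegative points of $[A_1,W_1]$ return by $G$ or by the convex branch $G^2$. If $\nu_1>1/2$, then $A_1<0$ and these are all the returns, so $p=0$ works.

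Suppose that $\nu_1\le1/2$. Put

$$d_1=W-\nu(W+\Xi),\qquad d_2=(1-2\nu_1)W_1,\qquad b=\min_{[W_1,\Xi]}G\le W_1,$$

and define

$$p_1(X)=\frac{\theta\,(X-d_1)_+}{2(1-\nu)W},\qquad p_2(X)=\frac{\theta\,(\min\{X,b\}-d_2)_+}{2(1-\nu_1)W_1},\qquad p=\max\{p_1,p_2\}.$$

On $[0,\Xi]$ we have $p_1\le\delta(\nu)\le\theta$ and $p_2\le\delta(\nu_1)\le\theta$.

*Proof of (P1).* Every return has the form (7). If $r=0$ or $y\ge0$, then Lemma 5(a) and $Y\le\Xi$ give

$$-\gamma\le-B_{\nu,W}(Y)\le p_1(Y).$$

Otherwise $\Xi<\phi(y)<Z$, so $Y<G(\Xi)=b$. Lemma 5(b) then gives

$$-\gamma\le-B_{\nu_1,W_1}(Y)\le p_2(Y).$$

*Proof of (P2).* It suffices to check (P2) for $p_1$ and $p_2$ separately.

Suppose that $p_1(X)>0$. Then $\nu>0$, and (4) gives $\phi(-\Xi^\alpha)\le d_1<X\le\Xi$. The convex function $G$ is at most $\Xi$ at both $\phi(-\Xi^\alpha)$ and $\Xi$. So the return is by $G$. Thus $\gamma\ge0$, and (5) gives $\gamma\ge p_1(X)-p_1(Y)$.

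Suppose that $p_2(X)>0$. Then $X>d_2\ge A_1$, so the return is by $G$ or $G^2$, and $\gamma\ge0$. If it is by $G$, then $Y\ge b$ and hence $p_2(Y)\ge p_2(X)$. If it is by $G^2$, then (5) for that branch gives $\gamma\ge p_2(X)-p_2(Y)$. ∎

Given $\tau\in C^1[0,\Xi]$ with $\tau(0)=0$, define $s$ on $[0,W_0]$ by

$$s(X)=\frac{\tau(T^nX)}{DT^n(X)}\quad\text{if }n=n(X)\le N\text{ and }T^nX\ne0,$$

and $s(X)=0$ otherwise. By (1), $s$ is continuous at points whose first entry into $[0,\Xi]$ is at $0$.

**Proposition 8.** *There is $\tau\in C^1[0,\Xi]$ with $\tau(0)=0$ and $\alpha^2\le\tau'\le1$ such that:*

- **(T1)** *every return with $Y>0$ satisfies $\tau'(Y)-\gamma\,\tau(Y)/Y\le\tau'(X)$;*
- **(T2)** *$s(\Xi)\le\tau(\Xi)$ and $s(\Xi+)\le\tau(\Xi)$.*

The left side of (T1) is the derivative of $(\tau\circ T^n)/DT^n$ at $X$.

*Proof.* **Step 1: locating $\Xi$.** We show that one of the following holds.

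1. There is a $0$-good window $(A,W)$ with $W>\Xi$ such that $T^iX\ge X$ for all $X\in(\Xi,W)$ and $1\le i\le N$.
2. There is a window satisfying (∗) with $W_1\le\Xi<W$.

We have $A_0<0$, since otherwise the orbit of $0$ would be $0,W_0,W_0,\dots$. So $(A_0,W_0)$ is a window. Its only branch is $T$, so it is $0$-good by (3). We start from this window.

Suppose that we have a $\nu$-good window $(A,W)$ with $W>\Xi$. If $\nu>0$, it satisfies (∗). If $\nu=0$, consider the open set

$$\Omega=\{X\in(\Xi,W):T^iX<X\text{ for some }1\le i\le N\}.$$

If $\Omega$ is empty, alternative 1 holds.

Otherwise put $\widehat W=\sup\Omega$. Then $T^i\widehat W\ge\widehat W$ for $1\le i\le N$, with equality for some $i$. So $\widehat W$ is the least point of a cycle, and $(A,\widehat W)$ is a window.

An orbit returning to this window within time $N$ cannot pass through $(\widehat W,W)$, since that interval misses $\Omega$. Hence its branches of time at most $N$ are restrictions of branches of $(A,W)$. They are convex, so $(A,\widehat W)$ is $0$-good. These finitely many branches cover $\Omega$, so one of them is a boundary branch. Thus $(A,\widehat W)$ satisfies (∗).

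Once (∗) holds, either alternative 2 holds or $\Xi<W_1$. In the latter case we repeat the argument with the window from Corollary 6. Each repetition passes a new point $Z$ of the finite set $\bigcup_{m\le2N}T^{-m}(0)$. So the process stops.

**Step 2: construction of $\tau$.** In alternative 1, every return is a first return to the window, so $p=0$ is an allowance. In alternative 2, Lemma 7 supplies an allowance $p$.

For a continuous function $\omega:[0,\Xi]\to[0,1]$, put $P(X)=\max_{[0,X]}p\omega$. The map

$$\omega\longmapsto1-\frac1X\int_0^XP$$

sends this space of functions to itself. It is a contraction in the supremum norm, with constant $\theta<1$. Let $\omega$ be its fixed point, and set $\tau(X)=X\omega(X)$.

Then $\tau'=1-P\in[\alpha^2,1]$. Since $P$ is nondecreasing, $\omega$ is nonincreasing. Condition (T1) becomes

$$P(X)\le P(Y)+\gamma\,\omega(Y). \tag{8}$$

If $p(X)=0$, then $P(X)=0$, and (8) follows from (P1). If $p(X)>0$, then $\gamma\ge0$, so we may assume that $P(X)>P(Y)$. Then $P(X)=p(x)\omega(x)$ for some $x\in(Y,X]$. By (P2),

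$$P(X)\le p(X)\omega(Y)\le(p(Y)+\gamma)\,\omega(Y)\le P(Y)+\gamma\,\omega(Y).$$

**Step 3: proof of (T2).** In alternative 1, $s=0$ on $(\Xi,W)$. Moreover, either $s(\Xi)=0$, or $\Xi$ returns to itself with derivative at least $1$. In both cases (T2) holds.

In alternative 2, the points of $[W_1,\Xi]$, and those slightly to the right of $\Xi$, first enter $[0,\Xi]$ by $G$. Hence $s(\Xi+)=s(\Xi)$. If $m>N$ or $\Xi\le Z$, then $s(\Xi)\le0$. Otherwise $\tau-s$ is nondecreasing on $[Z,\Xi]$ by (T1), and it equals $\tau(Z)>0$ at $Z$. ∎

## 5. Proof of Theorem C

### Nonnegativity

Fix $0<t<1$. For $0\le n<q$ put $a_n=t^n/DT^n(0)$, and let

$$\rho_t(X)=\sum_{X_n\le X}a_n .$$

This function is right-continuous, and $\rho_t(0)=1$. We claim that $\rho_t>0$ on $[0,W_0)$.

If not, there is $\Xi\in(0,W_0)$ with $\rho_t>0$ on $[0,\Xi)$ and $\rho_t(\Xi)\le0$. The orbit of $0$ then meets $(0,\Xi]$. Put $\kappa=(1-t)\alpha^2$, and choose $N$ so large that

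$$\Xi\sum_{n>N}|a_n|<\kappa\int_0^\Xi\rho_t . \tag{9}$$

Take $\tau$ from Proposition 8. On $[0,\Xi]$ define

$$h(X)=\tau(X)-t^{n(X)}s(X),$$

where the last term is $0$ if $n(X)>N$.

**The function $h(X)-\kappa X$ is nondecreasing.** Outside a finite set, (T1) gives $h'\ge(1-t)\tau'\ge\kappa$. A discontinuity can occur only at one of the finitely many points with $n=n(X)\le N$ and $T^nX=\Xi$. Near such a point,

$$h=\tau-t^n\,\frac{v\circ T^n}{DT^n}.$$

Here $v=\tau$ at and to the left of $\Xi$. Just to the right of $\Xi$, $v$ is $s$ times a constant in $[0,1]$.

By (T2), any jump of $v$ at $\Xi$ is downward. Therefore any jump of $(v\circ T^n)/DT^n$ is downward, for either sign of $DT^n$. So any jump of $h$ is upward, and the value at the point lies between the one-sided limits. This proves the assertion.

**Telescoping.** Let $j<k<q$ be consecutive times at which the orbit of $0$ visits $[0,\Xi]$. If $k-j\le N$, then

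$$a_j\,t^{k-j}s(X_j)=a_k\tau(X_k).$$

Also $\tau(X_0)=0$, and $s$ vanishes at the last visit before time $q$, if there is one. So in $\sum a_nh(X_n)$ only the terms $a_k\tau(X_k)$ that follow a gap longer than $N$ survive. Hence

$$\Big|\sum_{X_n\le\Xi}a_nh(X_n)\Big|\le\Xi\sum_{n>N}|a_n| . \tag{10}$$

**Summation by parts.** For any nondecreasing function $H$ on $[0,\Xi]$,

$$\sum_{X_n\le\Xi}a_n\big(H(\Xi)-H(X_n)\big)=\int_{H(0)}^{H(\Xi)}\Big(\sum_{X_n\le\Xi,\ H(X_n)\le u}a_n\Big)\,du\ge0 .$$

Indeed, for $u<H(\Xi)$ the inner sum is $\rho_t(X)$ for some $X<\Xi$, or $\rho_t(X-)$ for some $X\le\Xi$. Taking $H=h-\kappa X$ gives

$$h(\Xi)\rho_t(\Xi)\ge\kappa\int_0^\Xi\rho_t+\sum_{X_n\le\Xi}a_nh(X_n)>0,$$

by (9) and (10). But $h(\Xi)\ge0$ by (T2), while $\rho_t(\Xi)\le0$. This contradiction proves the claim.

Letting $t\uparrow1$ gives $\rho\ge0$ on $[0,W_0)$.

### Strict positivity of the full sum

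Now put $a_n=1/DT^n(0)$. For every $C^1$ function $\sigma$,

$$\sum_{n<q}a_n\sigma(X_n)=\sigma(W_0)\rho(W_0)-\int_0^{W_0}\rho\,\sigma' . \tag{11}$$

Take the Newton map $\mathcal N=X-T/T'=X-\alpha F/F'$, which satisfies $\mathcal N'=\Gamma$. We have

$$a_n\mathcal N(X_n)=a_nX_n-a_{n+1}X_{n+1},$$

where the last term is read as $0$ if $n+1=q$. The sum over $n$ is therefore zero, and (11) gives

$$\mathcal N(W_0)\,\rho(W_0)=\int_0^{W_0}\rho\,\Gamma . \tag{12}$$

In the interior of $I$ we have $\Gamma>0$. This holds by definition for Type II, and by Lemma 1(a) applied to $F^{-1}$ for Type I. Since $\rho\ge0$ and $\rho(0+)=1$, the right side of (12) is positive.

The critical point $Z_0$ of $T$ is nonnegative. Otherwise $T(0)\in(0,W_0)$, contrary to Lemma 3(a). Thus $\mathcal N(W_0)\ge\mathcal N(Z_0)=Z_0\ge0$, and (12) forces $\rho(W_0)>0$. ∎

## 6. Proofs of Theorems A and B

### Transversality in Theorem A

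Assume $\varepsilon\le1/2$, and let $c$ be periodic or summable. Then $f_c$ has a positive fixed point. This is clear for $c\le0$; for $c>0$ the bounded critical orbit increases to one.

Let $\beta$ be the largest fixed point, and let $\hat\beta<0$ be its other preimage. Points outside $[\hat\beta,\beta]$ escape to infinity, so $\hat\beta\le c<\beta$. Since $1/2\le\eta_c'\le3/2$,

$$|\hat\beta|\le3\beta,\qquad(\beta/2)^\ell\le\beta-c\le4\beta .$$

Hence $\beta$, $\hat\beta$ and $c$ are bounded in terms of $\ell$ alone.

On $I=[\hat\beta-c,\beta-c]$ put $F(X)=\eta_c(X+c)$, so that $T(X)=f_c(X+c)-c$. With constants depending only on $\ell$,

$$\Gamma=1-\alpha+O(\varepsilon),\qquad ST=-\frac{\ell^2-1}2\Big(\frac{F'}F\Big)^2+O(\varepsilon),\qquad S(F\circ T)=ST+O(\varepsilon).$$

We have $\theta/2<1-\alpha<\theta$, and $|F'/F|$ is bounded below. So $T$ is of Type II when $\varepsilon$ is small, and Theorem C applies.

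Write $\partial_cf_c=1+f_c'\xi$, where $\xi=\partial_c\eta_c/\eta_c'$ and $\xi(0)=0$. For $1\le n<q$ we have $a_nf_c'(c_n)=a_{n-1}$. Since $X_n=c_{n+1}-c$, shifting the index gives

$$Q=\sum_{n<q}a_n\sigma(X_n),\qquad\sigma(X)=1+\xi(X+c).$$

From (12), $\Gamma\ge\theta/2$ and $\mathcal N(W_0)\le W_0$, we get

$$\int_0^{W_0}|\rho|=\int_0^{W_0}\rho\le\frac{2W_0}\theta\,\rho(W_0).$$

Since $\|\sigma-1\|_{C^1}=O(\varepsilon)$, formula (11) gives

$$Q=(1+O(\varepsilon))\,\rho(W_0).$$

The implied constant depends only on $\ell$, so $Q>0$ for $\varepsilon$ small.

### Transversality in Theorem B

Put $T(X)=\lambda-\lambda g(\lambda-X)$ on $[\lambda-1,\lambda]$. This map is of Type I, with $F(X)=-\lambda^\alpha\eta(\lambda-X)$ and $W_0=\lambda$. We have $g(c_n)=c_{n+1}/\lambda=1-X_n/\lambda$. By (11), Theorem C and $\rho(0+)=1$,

$$Q=\frac1\lambda\int_0^\lambda\rho>0 .$$

### Monotonicity

This deduction follows Tsujii [Ts]. For a family whose turning point is a minimum, encode the kneading sequence by the signs $\vartheta_n(c)=\operatorname{sgn}Df_c^n(c_1)$, ordered lexicographically.

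Fix $n$. The word $(\vartheta_1,\dots,\vartheta_n)$ is locally constant except at periodic parameters $c_*$ of period $q\le n$. Near such a parameter, $\vartheta_1,\dots,\vartheta_{q-1}$ are constant, and $Q>0$ gives

$$\vartheta_q(c)=\operatorname{sgn}(c-c_*).$$

So every finite word, and hence the whole sequence, is nondecreasing in $c$. The sequence at a periodic parameter is taken at no other parameter.

The entropy, defined as the exponential growth rate of the lap numbers, is a nonincreasing function of the kneading sequence in this order [MT]. This completes the proof of Theorem A. For Theorem B, apply the same argument after replacing $x$ by $-x$ and $\lambda$ by $-\lambda$. ∎
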